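\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\def\sh{\mathbin{\sqcup\!\sqcup}}
\def\W{\mathcal W}
\def\Z{\mathcal Z}
\def\Q{\mathbb Q}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{{\rm\bf Remark}}[section]

\begin{document}

\title[Generators of multiple harmonic sums modulo $p$]{Multiple harmonic sums modulo $p$ are not generated by the sums of height one}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
M.~Hoffman conjectured that, modulo a prime $p,$ every multiple harmonic sum is a rational linear combination of products of the height one sums with indices $(1,\ldots,1,2h).$ We show unconditionally that this conjecture fails in some weight below $450,$ and in an infinite sequence of weights with bounded gaps. It remains false if one admits as generators all sums whose height is at most one fortieth of their weight, and asks for the congruences only on a set of primes of positive density. The proof rests on a lower bound: the sums of weight at most $w$ span a space of dimension at least $2^{w/3}/(6w+6).$
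\end{abstract}

\maketitle

\section{Introduction}

Congruences for truncated binomial series are usually expressed through multiple harmonic sums, so one would like to have a short list of such sums from which all the others can be obtained. We show that no short list exists. We begin with the definitions.

An {\it index} is a sequence ${\bf s}=(s_1,\ldots,s_r)$ of positive integers. Its {\it weight} is $|{\bf s}|=s_1+\cdots+s_r,$ and its {\it height} is the number of entries greater than $1.$ The {\it multiple harmonic sum} (MHS) and its non-strict version are
\begin{equation*}
H_n({\bf s})=\sum_{1\le k_1<\cdots<k_r\le n}\frac{1}{k_1^{s_1}\cdots k_r^{s_r}},\qquad
S_n({\bf s})=\sum_{1\le k_1\le\cdots\le k_r\le n}\frac{1}{k_1^{s_1}\cdots k_r^{s_r}},
\end{equation*}
with $H_n(\emptyset)=S_n(\emptyset)=1.$ Each sum of one kind is an integral combination of sums of the other kind of the same weight. By the stuffle relations, a product of MHSs of weights $k$ and $l$ is an integral combination of MHSs of weight $k+l.$

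The residues of $H_{p-1}({\bf s})$ modulo a prime $p$ were first studied systematically by Hoffman \cite{Ho} and Zhao \cite{Zh1,Zh2}. Let $c_w$ be the least number of MHSs of weight $w$ whose rational linear combinations give all MHSs of that weight modulo every prime $p>w+1.$ Hoffman's computations, completed in weights $7$ and $9$ by Kh.~Hessami Pilehrood, T.~Hessami Pilehrood and Tauraso \cite{HHT}, show that $c_w\le 2$ for $w\le 9.$ All the generators in this range are products of the {\it height one sums}
\begin{equation}\label{h1}
S_{p-1}(1,\ldots,1,2h).
\end{equation}
Hoffman conjectured that the pattern persists (see \cite{Ho} and \cite[Section 1]{HHT}).

\medskip

\noindent{\bf Hoffman's conjecture.} {\it Every MHS of weight $w$ is congruent, modulo all large primes, to a fixed rational linear combination of products of the sums \eqref{h1} of total weight $w.$}

\medskip

Kaneko and Zagier \cite{KZ} introduced a convenient language for such statements. For an infinite set $P$ of primes, consider the $\Q$-algebra
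\begin{equation*}
{\mathcal A}_P=\prod_{p\in P}{\mathbb Z}/p{\mathbb Z}\Big/\bigoplus_{p\in P}{\mathbb Z}/p{\mathbb Z}
\end{equation*}
and its elements $\zeta_P({\bf s})=(H_{p-1}({\bf s})\bmod p)_{p\in P},$ the {\it finite multiple zeta values}. Let $\Z_w(P)$ be the $\Q$-span of the $\zeta_P({\bf s})$ with $|{\bf s}|=w,$ and put
\begin{equation*}D_w(P)=\dim_{\Q}\bigl(\Z_0(P)+\Z_1(P)+\cdots+\Z_w(P)\bigr).
\end{equation*}
We omit $P$ when it is the set of all primes. Clearly $c_w\ge\dim\Z_w.$

Zagier conjectured that $\dim\Z_w=d_{w-3},$ where $d_0=d_2=1,$ $d_1=0$ and $d_w=d_{w-2}+d_{w-3}.$ These numbers grow like $(1.3247\ldots)^w.$ The upper bound is known, and Seki \cite{Se} has proved that Zhao's conjectural basis spans $\Z_w.$ Zagier's conjecture is incompatible with Hoffman's, because the products of the sums \eqref{h1} are too few. Deciding between the two requires a lower bound, and for a long time it was not even known that $\Z_w\ne0$ for some $w>0.$ This was settled by Matsusaka \cite{Ma}, who showed that $\Z_3$ and $\Z_5$ are not both zero. Bachmann \cite{Ba} then proved that $\Z_3\ne0,$ and a positive density version of his result is given in \cite{NW}.

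In this paper we disprove Hoffman's conjecture. We show that it fails in some weight below $450$ (Theorem \ref{T2}). We also show that it cannot be repaired by allowing generators of any bounded height: the height of the generators has to grow linearly with the weight (Theorem \ref{T3} and Corollary \ref{C3}). Both results follow from the inequality
\begin{equation}\label{main}
D_w\ge\frac{2^{w/3}}{6(w+1)},\qquad 2^{1/3}=1.2599\ldots,
\end{equation}
and its analogue for sets of primes of positive density (Theorem \ref{T1}). This falls short of Zagier's conjecture, since the right-hand side is only about $d_w^{\,0.82}.$ The method does not exhibit a particular index for which Hoffman's conjecture fails.

Our starting point is due to Matsusaka \cite{Ma}. If a fixed rational matrix reduces modulo $p$ to a pairing on a space of dimension $p,$ then its minors are divisible by high powers of many primes. Determinants of a related kind appear in Fauzan's proof of the irrationality of $\zeta(5)$ \cite{Fa}. In \cite{Ma,Ba} the matrix is rational because all the sums occurring in it are assumed to vanish. Here we make no such assumption. We expand the sums in a basis, stack the resulting rational matrices, and show that the stack is non-degenerate by a multiplicity estimate of Shidlovsky type \cite{Sh,BB}. Such estimates were applied to zeta values by Fischler \cite{Fi}. The case we need is proved in full below.

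\section{Identities for truncated multiple polylogarithms}

We identify the index $(s_1,\ldots,s_r)$ with the word $yx^{s_1-1}\cdots yx^{s_r-1}$ in two letters, so that the weight becomes the length $|u|$ of the word $u.$ Let $\W$ be the set of these words, that is, the empty word and all words beginning with $y.$ Let $\W_k$ and $\W_{\le k}$ be its subsets of words of length $k$ and of length at most $k.$ For $k\ge1$ they have $2^{k-1}$ and $2^k$ elements. Every function of words is extended by linearity.

The multiple polylogarithms are defined by $L_\emptyset(z)=1$ and
\begin{equation*}
L_{\bf s}(z)=\sum_{1\le k_1<\cdots<k_r}\frac{z^{k_r}}{k_1^{s_1}\cdots k_r^{s_r}}.
\end{equation*}
Write $[z^k]f$ for the coefficient of $z^k$ in $f.$ Then $H_n(u)=\sum_{k=0}^n[z^k]L_u,$ and for $k\ge1$ we have
\begin{equation}\label{coef}
k[z^k]L_{ux}=[z^k]L_u\quad(u\ne\emptyset),\qquad k[z^k]L_{uy}=H_{k-1}(u).
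\end{equation}
Equivalently, $L_{ux}'=L_u/z$ and $L_{uy}'=L_u/(1-z).$ By the Leibniz rule, $L_uL_v=L_{u\sh v},$ where the shuffle product is defined by $u\sh\emptyset=\emptyset\sh u=u$ and
\begin{equation}\label{shuffle}
ue\sh vf=(u\sh vf)e+(ue\sh v)f,\qquad e,f\in\{x,y\}.
\end{equation}

Let $\theta:\W_{\le w}\to\Q$ be an arbitrary map. For $n\ge1$ we define rational-valued functions $\gamma_n^\theta$ on $\W_{\le w+1}$ by
\begin{equation}\label{rec}
\gamma_n^\theta(\emptyset)=0,\qquad
\gamma_n^\theta(ux)=-\frac{\gamma_n^\theta(u)}{n},\qquad
\gamma_n^\theta(uy)=\frac1n\Bigl(\sum_{m=1}^n\gamma_m^\theta(u)-\theta(u)\Bigr).
\end{equation}
They depend linearly on $\theta.$ We put $\Lambda_n=\operatorname{lcm}(1,\ldots,n).$

\begin{lemma}\label{l21}
Let $u\in\W_{\le w+1}$ and $n\ge1.$
\begin{itemize}
\item[(a)] We have $|\gamma_n^\theta(u)|\le|u|\max|\theta|.$ If $Q$ is a common denominator of the values of $\theta,$ then $Q\Lambda_n^{|u|}\gamma_n^\theta(u)$ is an integer.
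\item[(b)] Let $p>n$ be a prime. If $\theta(v)$ is $p$-integral and congruent to $H_{p-1}(v)$ modulo $p$ for every $v\in\W_{\le w},$ then
\begin{equation*}
\gamma_n^\theta(u)\equiv[z^{p-n}]L_u\pmod p.
\end{equation*}
\end{itemize}
\end{lemma}
\begin{proof}
Part (a) follows from \eqref{rec} by induction on $|u|.$ For (b), note that $[z^{p-n}]L_\emptyset=0,$ and that \eqref{coef} with $k=p-n$ gives
\begin{equation*}
-n[z^{p-n}]L_{ux}\equiv[z^{p-n}]L_u,\qquad
-n[z^{p-n}]L_{uy}\equiv H_{p-1}(u)-\sum_{m=1}^n[z^{p-m}]L_u
\end{equation*}
modulo $p.$ This is the recursion \eqref{rec}.
\end{proof}

Let $a,b,N,M$ be positive integers and $w=a+b-1.$ We consider the matrix
\begin{equation*}
K^\theta=\bigl(\gamma_{i+j+1}^\theta(u\sh v)\bigr),
\end{equation*}
whose rows are indexed by the pairs $(u,i)$ with $u\in\W_a,$ $0\le i<N,$ and whose columns are indexed by the pairs $(v,j)$ with $v\in\W_{\le b},$ $0\le j<M.$ The next lemma is the shuffle counterpart of the rank bound in \cite[Section 2]{Ma}.

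\begin{lemma}\label{l22}
Let $p\ge N+M$ be a prime, and let $\theta$ be as in Lemma {\rm\ref{l21}(b)}. Then the rank of $K^\theta$ modulo $p$ is at most $p.$
\end{lemma}
\begin{proof}
Since $i+j+1<p,$ we have
\begin{equation*}
\gamma_{i+j+1}^\theta(u\sh v)\equiv[z^{p-1}]\bigl(z^iL_u\cdot z^jL_v\bigr)
=\sum_{k=0}^{p-1}[z^k](z^iL_u)\cdot[z^{p-1-k}](z^jL_v)\pmod p.
\end{equation*}
All the coefficients on the right are $p$-integral. Hence $K^\theta$ is congruent to a sum of $p$ matrices of rank at most one.
\end{proof}

Finally, we introduce the generating functions
\begin{equation*}
Y^\theta(u)=\sum_{n=1}^\infty\gamma_n^\theta(u)t^n,
\end{equation*}
which converge for $|t|<1$ by Lemma \ref{l21}(a), and the differential forms
\begin{equation*}
\omega_x=-\frac{dt}{t},\qquad\omega_y=\frac{dt}{t(1-t)},\qquad\eta=\omega_x+\omega_y=\frac{dt}{1-t}.
\end{equation*}
Define $\widehat\theta$ on $\W_{\le w+1}$ by $\widehat\theta(uy)=\theta(u)$ and $\widehat\theta(ux)=\widehat\theta(\emptyset)=0.$ Multiplying \eqref{rec} by $nt^{n-1}$ and summing over $n,$ we get $Y^\theta(\emptyset)=0$ and
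\begin{equation}\label{ode}
dY^\theta(ue)=Y^\theta(u)\,\omega_e-\widehat\theta(ue)\,\eta,\qquad e\in\{x,y\},\quad ue\in\W_{\le w+1}.
\end{equation}

\section{Auxiliary results}

On the disc $|t-1/2|<1/2$ we define an iterated integral $I(u)$ for every word $u$ in $x,y,$ not necessarily in $\W,$ by
\begin{equation*}
I(\emptyset)=1,\qquad I(ue)=\int_{1/2}^tI(u)\,\omega_e.
\end{equation*}
Let $\tau$ be the local parameter $t,$ $1-t$ or $1/t$ at $0,$ $1$ or $\infty.$ We say that a function has {\it order at least $k$} at one of these points if it is $\tau^k$ times a polynomial in $\log\tau$ with coefficients holomorphic at $\tau=0.$ We use the following standard facts.

\begin{enumerate}
\item[(i)] Each $I(u)$ continues analytically along every path in ${\mathbb C}\setminus\{0,1\},$ and each branch has order at least $0$ at $0,$ $1$ and $\infty.$ This follows by induction on $|u|,$ since $\omega_x$ and $\omega_y$ have only simple poles.

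\item[(ii)] By the prime number theorem, $\log\Lambda_n\sim\sum_{p\le n}\log p\sim n.$ By partial summation, for fixed $0<\alpha<\beta$ and $N\to\infty,$
\begin{equation*}
\sum_{\alpha N<p\le\beta N}(\beta N-p)\log p=\frac{(\beta-\alpha)^2}{2}N^2+o(N^2).
\end{equation*}
\end{enumerate}

The first lemma is well known (see \cite{MPH}). We include the proof, which is short.

\begin{lemma}\label{l31}
The functions $I(u)$ are linearly independent over ${\mathbb C}(t).$
\end{lemma}
\begin{proof}
Suppose that there is a non-trivial relation $\sum r_uI(u)=0.$ Choose one in which the maximal length $k$ of a word is least, and then the number of words of length $k$ is least. Clearly $k\ge1,$ and we may assume that $r_u=1$ for some $u$ of length $k.$ By minimality the derivative of the relation is trivial, so that
\begin{equation*}
dr_u+r_{ux}\omega_x+r_{uy}\omega_y=0\qquad\text{for all }u.
\end{equation*}
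Hence the $r_u$ with $|u|=k$ are constants. For $|u|=k-1,$ the residues at $1$ and $0$ now give $r_{uy}=r_{ux}=0,$ which is a contradiction.
\end{proof}

The second lemma is a simple case of the multiplicity estimates of \cite{Sh,BB}.

\begin{lemma}\label{l32}
Let $A,B$ be constant strictly lower triangular $\ell\times\ell$ matrices, and let ${\bf P}$ be a row of $\ell$ polynomials of degree less than $N.$ Let ${\mathcal R}$ be the space of the functions ${\bf P}{\bf y},$ where ${\bf y}$ runs through the solutions of
\begin{equation*}
d{\bf y}=(A\omega_x+B\omega_y){\bf y}.
\end{equation*}
If ${\mathcal R}$ contains $k\ge1$ functions that are linearly independent over ${\mathbb C}$ and have order at least $T$ at $0,$ then $kT\le\ell N+\ell^2.$
\end{lemma}
\begin{proof}
Since the system is strictly triangular, the components of its solutions are ${\mathbb C}$-linear combinations of the $I(u),$ and its monodromy is unipotent. The space ${\mathcal R}$ is a quotient of the space of solutions. Its dimension $\mu$ is therefore at most $\ell,$ and its monodromy is unipotent as well.

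Complete the $k$ given functions to a basis of ${\mathcal R},$ and let $V\ne0$ be the Wronskian of this basis. Then $V$ is single-valued and holomorphic on ${\mathbb C}\setminus\{0,1\}.$ Differentiation lowers the order by at most one at $0$ and at $1,$ and raises it by at least one at $\infty.$ By (i), the orders of $V$ at $0,$ $1,$ $\infty$ are at least
\begin{equation*}
kT-\binom\mu2,\qquad-\binom\mu2,\qquad-\mu(N-1)+\binom\mu2.
\end{equation*}
As $V$ is single-valued, no logarithms occur in its expansions, so $V$ is a rational function with no poles outside these three points. Consequently the three numbers above have a non-positive sum, which gives $kT\le\mu(N-1)+\binom\mu2.$
\end{proof}

The last lemma allows us to eliminate unknown residues.

\begin{lemma}\label{l33}
Let $A_1,\ldots,A_D$ be integer matrices of the same size, with $R$ rows and with entries of absolute value at most $G,$ where $G\ge1.$ Suppose that every relation $f_1A_1+\cdots+f_DA_D=0$ with $f_\nu\in\Q^R$ has $f_1=0.$ Then there is an integer $\Delta$ with
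\begin{equation*}
0<|\Delta|\le(DRG)^{DR}
\end{equation*}
and the following property. If $p$ is a prime, $\xi_2,\ldots,\xi_D$ are integers, and the matrix $A_1+\xi_2A_2+\cdots+\xi_DA_D$ has rank $\rho$ modulo $p,$ then $p^{R-\rho}$ divides $\Delta.$
\end{lemma}
\begin{proof}
Let $s$ be the dimension of the space spanned by the rows of $A_2,\ldots,A_D,$ and choose $s$ of these rows that form a basis. Together with the rows of $A_1$ they give $s+R\le DR$ linearly independent vectors. Choose $s+R$ columns for which the corresponding minor $\Delta$ is non-zero, and delete all the other columns. The bound for $|\Delta|$ is clear.

The rows of $A_2,\ldots,A_D$ now span an $s$-dimensional subspace of $\Q^{s+R}.$ Hence there is $U\in GL_{s+R}({\mathbb Z})$ such that the last $R$ columns of $A_\nu U$ vanish for all $\nu\ge2.$ Let $C$ be the square matrix formed by the last $R$ columns of $A_1U.$ Multiplication by $U$ makes our minor block triangular, so $\det C$ divides $\Delta.$ On the other hand, $C$ is a submatrix of $(A_1+\xi_2A_2+\cdots+\xi_DA_D)U.$ Its rank modulo $p$ is thus at most $\rho,$ and $p^{R-\rho}$ divides $\det C.$
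\end{proof}

\section{A zero estimate and the main inequality}

We now verify the hypothesis of Lemma \ref{l33} for the matrices $K^\theta.$ Nothing is assumed about the maps $\theta_\nu$ except their values at the empty word.

\begin{theorem}\label{zero}
Let $\theta_1,\ldots,\theta_D:\W_{\le a+b-1}\to\Q$ satisfy $\theta_1(\emptyset)=1$ and $\theta_\nu(\emptyset)=0$ for $\nu\ge2.$ Put $\ell=2^aD+2^b,$ and suppose that
\begin{equation}\label{cond}
2^bM>2^aDN+\ell^2.
\end{equation}
If $f_1K^{\theta_1}+\cdots+f_DK^{\theta_D}=0$ for some rational row vectors $f_\nu,$ then $f_1=0.$
\end{theorem}
\begin{proof}
Write $f_\nu=(f_{\nu,u,i})$ and $Y_\nu=Y^{\theta_\nu},$ and put
\begin{equation*}
P_{\nu,u}(t)=\sum_{i=0}^{N-1}f_{\nu,u,i}\,t^{N-1-i},\qquad u\in\W_a.
\end{equation*}
The entry $(v,j)$ of $\sum f_\nu K^{\theta_\nu}$ is the coefficient of $t^{N+j}$ in $\sum_{\nu,u}P_{\nu,u}Y_\nu(u\sh v).$ Hence for every $v\in\W_{\le b}$ there is a polynomial $Q_v$ of degree less than $N$ such that
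\begin{equation}\label{rem}
\rho_v:=\sum_{\nu=1}^D\sum_{u\in\W_a}P_{\nu,u}Y_\nu(u\sh v)-Q_v=O(t^{N+M}).
\end{equation}

First we relate these remainders to a single differential system of size $\ell.$ Its unknowns are $F_q$ for $q\in\W_{\le b},$ and $E_{\nu,u}$ for $1\le\nu\le D,$ $u\in\W_{\le a}.$ Its equations are
\begin{equation}\label{sys}
\begin{split}
dF_q&=-F_{qx}\,\omega_x-F_{qy}\,\omega_y,\\
dE_{\nu,\emptyset}&=-\sum_{q\in\W_{\le b}}\widehat\theta_\nu(q)F_q\,\eta,\\
dE_{\nu,ue}&=E_{\nu,u}\,\omega_e-\sum_{q\in\W_{\le b}}\widehat\theta_\nu(ue\sh q)F_q\,\eta,
\end{split}
\end{equation}
where $F_q=0$ for $q\notin\W_{\le b}.$ List the $F_q$ by decreasing length of $q,$ and then the $E_{\nu,u}$ by increasing length of $u.$ In this order the system has the form required in Lemma \ref{l32}.

Let $\overline r$ denote the word $r$ read backwards. For $v\in\W_{\le b}$ put
\begin{equation*}
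F_q^v=\begin{cases}(-1)^{|r|}I(\overline r)&\text{if }v=qr,\\ 0&\text{if $v$ does not begin with $q$,}\end{cases}
\qquad E_{\nu,u}^v=\sum_{q\in\W_{\le b}}Y_\nu(u\sh q)F_q^v.
\end{equation*}
This is a solution of \eqref{sys}. The first equation follows from the definition of $I.$ For the other two, we compute $dY_\nu(u\sh q)$ by \eqref{shuffle} and \eqref{ode}. The terms in which the last letter of $q$ is removed add up to $\sum_{q,e}Y_\nu(u\sh q)F^v_{qe}\,\omega_e$ and cancel against $\sum_qY_\nu(u\sh q)\,dF_q^v.$ The remaining terms are those in \eqref{sys}.

By \eqref{rem} and (i), each of the $2^b$ functions
\begin{equation}\label{Rv}
R_v:=\sum_{q}\rho_qF_q^v=\sum_{\nu=1}^D\sum_{u\in\W_a}P_{\nu,u}E_{\nu,u}^v-\sum_qQ_qF_q^v,\qquad v\in\W_{\le b},
\end{equation}
has order at least $N+M$ at $0.$ The polynomials on the right do not depend on $v.$ If the $R_v$ were linearly independent over ${\mathbb C},$ Lemma \ref{l32} would give $2^b(N+M)\le\ell N+\ell^2,$ contrary to \eqref{cond}. So there is a non-trivial relation
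\begin{equation}\label{dep}
\sum_v\alpha_vR_v=0,\qquad\alpha_v\in{\mathbb C}.
\end{equation}

Next we find the longest iterated integrals in $R_v.$ Let ${\mathcal I}_k$ be the ${\mathbb C}$-span of the $I(u)$ with $|u|\le k.$ Fix $v$ of length $l,$ so that $F_q^v\in{\mathcal I}_{l-|q|},$ and put
\begin{equation*}
\sigma(\emptyset)=-(x+y),\qquad\sigma(v)=(-1)^l\,\overline r\,(xy-yx)\quad\text{for }v=yr.
\end{equation*}
We claim that
\begin{equation}\label{top}
E_{\nu,yu}^v\equiv\theta_\nu(\emptyset)\,I(\sigma(v)u)\pmod{{\mathcal I}_{l+|u|}},\qquad yu\in\W_{\le a}.
\end{equation}
Consider first $u=\emptyset.$ If $l=0,$ then $E^v_{\nu,\emptyset}=0$ and $dE^v_{\nu,y}=-\theta_\nu(\emptyset)\eta,$ as required. If $v=yr,$ then $\widehat\theta_\nu(\emptyset)=0$ and $\widehat\theta_\nu(y)=\theta_\nu(\emptyset),$ so the second equation in \eqref{sys} gives
\begin{equation*}
E_{\nu,\emptyset}^v\equiv(-1)^l\theta_\nu(\emptyset)\,I\bigl(\overline r\,(x+y)\bigr)\pmod{{\mathcal I}_{l-1}}.
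\end{equation*}
Since $F^v_\emptyset=(-1)^lI(\overline ry),$ the third equation gives
\begin{equation*}
E_{\nu,y}^v\equiv(-1)^l\theta_\nu(\emptyset)\,I\bigl(\overline r\,(x+y)y-\overline r\,y(x+y)\bigr)=\theta_\nu(\emptyset)\,I(\sigma(v))\pmod{{\mathcal I}_l}.
\end{equation*}
The general case follows by induction on $|u|,$ because every primitive of the last sum in \eqref{sys} belongs to ${\mathcal I}_{l+1}.$

Now let $l$ be the greatest length of a word $v$ with $\alpha_v\ne0,$ and put $\sigma=\sum_{|v|=l}\alpha_v\sigma(v).$ This is a non-zero combination of words of length $l+1.$ By Lemma \ref{l31}, the terms of length $l+a$ in \eqref{dep} add up to zero. The functions $F_q^v$ contribute no such terms, since $a\ge1.$ Therefore \eqref{Rv} and \eqref{top} yield
\begin{equation*}
\sum_{|u|=a-1}P_{1,yu}(t)\,I(\sigma u)=0.
\end{equation*}
For different $u$ the combinations $\sigma u$ have no word in common. Applying Lemma \ref{l31} once more, we find that all the $P_{1,yu}$ vanish, that is, $f_1=0.$
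\end{proof}

\begin{corollary}\label{ineq}
Let $P$ be an infinite set of primes, and let $a,b$ be positive integers. Put $D=D_{a+b-1}(P),$ $\lambda=2^{a-b}D$ and $R=2^{a-1}N.$ Then, as $N\to\infty,$
\begin{equation}\label{eqineq}
\sum_{\substack{p\in P\\(1+\lambda)N<p\le R}}(R-p)\log p\le(a+b)(1+\lambda)DRN+o(N^2).
\end{equation}
\end{corollary}
\begin{proof}
Let $w=a+b-1.$ Choose a basis $\xi_1=1,\xi_2,\ldots,\xi_D$ of $\Z_0(P)+\cdots+\Z_w(P),$ and write
\begin{equation*}
\zeta_P(u)=\sum_{\nu=1}^D\theta_\nu(u)\xi_\nu,\qquad u\in\W_{\le w},\quad\theta_\nu(u)\in\Q.
\end{equation*}
Then $\theta_1(\emptyset)=1$ and $\theta_\nu(\emptyset)=0$ for $\nu\ge2.$ Let $Q$ be a common denominator of the numbers $\theta_\nu(u).$ For every sufficiently large $p\in P$ there are integers $\xi_{1,p}=1,\xi_{2,p},\ldots,\xi_{D,p}$ such that
\begin{equation}\label{red}
H_{p-1}(u)\equiv\sum_{\nu=1}^D\xi_{\nu,p}\,\theta_\nu(u)\pmod p,\qquad u\in\W_{\le w}.
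\end{equation}
None of these choices depends on $N.$

Take $M=\lfloor\lambda N\rfloor+\ell^2+1$ with $\ell=2^aD+2^b,$ so that \eqref{cond} holds. By Lemma \ref{l21}(a) and (ii), the matrices
\begin{equation*}
A_\nu=Q\Lambda_{N+M}^{a+b}K^{\theta_\nu}
\end{equation*}
have integer entries bounded by a number $G$ with $\log G=(a+b)(1+\lambda)N+o(N).$ They have $R$ rows, and by Theorem \ref{zero} they satisfy the hypothesis of Lemma \ref{l33}. For the integer $\Delta$ given by that lemma we have
\begin{equation*}
\log|\Delta|\le(a+b)(1+\lambda)DRN+o(N^2).
\end{equation*}

Let $N$ be large, and let $p\in P$ satisfy $N+M\le p\le R.$ By \eqref{red}, Lemma \ref{l22} applies to $\theta=\sum\xi_{\nu,p}\theta_\nu.$ Since $K^\theta$ is linear in $\theta,$ the matrix $\sum\xi_{\nu,p}A_\nu$ has rank at most $p$ modulo $p.$ Hence $p^{R-p}$ divides $\Delta.$ Multiplying over these primes gives \eqref{eqineq}, because the boundedly many primes between $(1+\lambda)N$ and $N+M$ contribute only $O(N\log N).$
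\end{proof}

\section{Results on generators modulo $p$}

The {\it upper density} of a set $P$ of primes is
\begin{equation*}
\delta(P)=\limsup_{X\to\infty}\frac1X\sum_{p\in P,\ p\le X}\log p.
\end{equation*}

\begin{theorem}\label{T1}
For every positive integer $a$ and every infinite set $P$ of primes,
\begin{equation*}
D_{3a-1}\ge\frac{2^a}{13a},\qquad D_{3a-1}(P)\ge\frac{\delta(P)2^a-8}{48a}.
\end{equation*}
\end{theorem}

Taking $a=\lfloor(w+1)/3\rfloor$ we get \eqref{main}, which is trivial for $w\le1.$ In particular, $1+c_1+\cdots+c_w\ge2^{w/3}/(6w+6).$

\begin{theorem}\label{T2}
Hoffman's conjecture is false. More precisely, there is an index ${\bf s}$ with $|{\bf s}|<450$ such that $H_{p-1}({\bf s})$ is not congruent, modulo all large primes, to any rational linear combination of products of the sums \eqref{h1} of total weights less than $450.$ The same holds with the sums $H_{p-1}(1,\ldots,1,2h)$ in place of \eqref{h1}.
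\end{theorem}

\begin{theorem}\label{T3}
Let $\delta(P)>0.$ There are constants $c>0$ and $g\in{\mathbb N}$ such that, for all large $w,$
\begin{equation}\label{gaps}
\max_{w-g<k\le w}\dim\Z_k(P)\ge c\,\frac{2^{w/3}}{w^2}.
\end{equation}
Suppose moreover that $1\le\kappa<2^{1/3},$ and that for each $m\ge1$ we are given $O(\kappa^m)$ elements of $\Z_m(P),$ called generators of weight $m.$ Then for every large $w$ there is an index ${\bf s}$ with $w-g<|{\bf s}|\le w$ such that $\zeta_P({\bf s})$ is not a rational linear combination of products of generators of total weights at most $w.$
\end{theorem}

\begin{corollary}\label{C3}
For any fixed $h\ge0,$ the conclusion of Theorem \ref{T3} holds when the generators are all the sums $H_{p-1}({\bf s})$ and $S_{p-1}({\bf s})$ of height at most $h+|{\bf s}|/40.$
\end{corollary}
\begin{proof}
There are $\binom m{2j}$ indices of weight $m$ and height $j,$ and
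\begin{equation*}
\sum_{j\le h+m/40}\binom m{2j}\le19^{2h+m/20}\Bigl(1+\frac1{19}\Bigr)^m=O(1.22^m).
\end{equation*}
Since $1.22<2^{1/3},$ Theorem \ref{T3} applies.
\end{proof}

\begin{remark}
{\rm The height of an index is at most half its weight, so Corollary \ref{C3} is best possible apart from the constant $1/40.$ Theorem \ref{T3} also applies to the families $(1,\ldots,1,c,1,\ldots,1)$ and $(2,\ldots,2,c,2,\ldots,2)$ studied in \cite{HHT}, which have $O(m^2)$ members of weight $m.$}
\end{remark}

\section{Proofs of Theorems \ref{T1}--\ref{T3}}

{\bf Proof of Theorem \ref{T1}.}
We apply Corollary \ref{ineq} with $b=2a,$ so that $\lambda=D/2^a.$

Let $P$ first be the set of all primes. For $a\le6$ we have $2^a<13a,$ and there is nothing to prove. Let $a\ge7,$ and suppose that $D<2^a/(13a).$ Then $\lambda<1/(13a)\le1/91.$ By (ii), inequality \eqref{eqineq} gives
\begin{equation*}
\tfrac12\bigl(2^{a-1}-1-\lambda\bigr)^2\le3a(1+\lambda)\,2^{a-1}D.
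\end{equation*}
Dividing by $2^{2a-1}$ we obtain
\begin{equation*}
0.24<\Bigl(\frac12-\frac{1+\lambda}{2^a}\Bigr)^2\le3a\lambda(1+\lambda)<\frac3{13}\cdot\frac{92}{91}<0.24,
\end{equation*}
which is impossible.

Now let $P$ be arbitrary and $\delta=\delta(P).$ We may assume that $D\le2^a,$ so that $\lambda\le1.$ Consecutive values of $R/2=2^{a-2}N$ differ by a constant. Hence we can let $N$ tend to infinity along a sequence on which the sum of $\log p$ over $p\in P,$ $p\le R/2,$ is $\delta R/2+o(N).$ Keeping in \eqref{eqineq} only the primes with $2N<p\le R/2,$ we get
\begin{equation*}
\frac R2\Bigl(\frac{\delta R}2-2N\Bigr)\le6aDRN+o(N^2).
\end{equation*}
Thus $\delta2^{a-2}-2\le12aD,$ which is the second assertion. \qed

\medskip

{\bf Proof of Theorem \ref{T2}.}
Suppose that we have $g_m$ generators of each weight $m\ge1.$ Let $\Pi_w$ be the number of monomials in them of total weight at most $w,$ the empty one included. For every $\tau>0,$
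\begin{equation}\label{count}
\Pi_w\le e^{\tau w}\prod_{m=1}^\infty\bigl(1-e^{-\tau m}\bigr)^{-g_m}.
\end{equation}
For either version of the height one sums we have $g_m\le m/2.$ Therefore
\begin{equation*}
\begin{split}
\log\Pi_w&\le\tau w+\frac12\sum_{k=1}^\infty\frac1k\sum_{m=1}^\infty me^{-\tau km}\\
&=\tau w+\sum_{k=1}^\infty\frac{1}{8k\sinh^2(\tau k/2)}\le\tau w+\frac{\zeta(3)}{2\tau^2}.
\end{split}
\end{equation*}
With $w=449$ and $\tau=1/7$ this gives $\log\Pi_{449}<64.2+29.5<94.$ On the other hand, Theorem \ref{T1} with $a=150$ gives
\begin{equation*}
\log D_{449}\ge150\log2-\log1950>96.
\end{equation*}
So the monomials of weight at most $449$ cannot span $\Z_0+\cdots+\Z_{449}.$ \qed

\medskip

{\bf Proof of Theorem \ref{T3}.}
We first show that for some non-empty index ${\bf t}$ the set
\begin{equation*}
P'=\{p\in P:\ H_{p-1}({\bf t})\not\equiv0\pmod p\}
\end{equation*}
has positive upper density. Suppose that this is not the case, and fix $w.$ Removing from $P$ finitely many sets of density zero, we obtain a set $P''$ with $\delta(P'')=\delta(P)$ and $D_w(P'')=1.$ For large $w$ this contradicts Theorem \ref{T1}.

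Put $g=|{\bf t}|.$ By Theorem \ref{T1} applied to $P',$ there is $c>0$ such that, for every large $w,$ some $k\le w$ satisfies
\begin{equation*}
\dim\Z_k(P')\ge\frac{D_w(P')}{w+1}\ge c\,\frac{2^{w/3}}{w^2}.
\end{equation*}
The element $\zeta_{P'}({\bf t})$ is invertible in ${\mathcal A}_{P'}.$ By the stuffle relations, multiplication by it embeds $\Z_k(P')$ in $\Z_{k+g}(P'),$ so we may assume that $w-g<k\le w.$ Since $\Z_k(P)$ maps onto $\Z_k(P'),$ this proves \eqref{gaps}.

Finally, let $g_m=O(\kappa^m),$ and choose $\tau$ with $\kappa<e^\tau<2^{1/3}.$ Then the product in \eqref{count} converges, and $\Pi_w=O(e^{\tau w}).$ For large $w$ this is smaller than the right-hand side of \eqref{gaps}, and the second assertion follows. \qed

\end{document}
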